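\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label={\rm(\roman*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\OO{\mathcal{O}}
\def\m{\mathfrak{m}}
\def\Def{\operatorname{Def}}
\def\Spec{\operatorname{Spec}}
\def\Sym{\operatorname{Sym}}
\def\Coker{\operatorname{Coker}}
\def\Hom{\operatorname{Hom}}
\def\pr{\operatorname{pr}}
\def\ev{\mathrm{ev}}
\newcommand{\lra}{\longrightarrow}

\title{Smoothings of Gorenstein singularities of multiplicity six}
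\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every isolated Gorenstein singularity of multiplicity at most $6$ and dimension at most $3$ is smoothable. Multiplicity $6$ is the first case beyond the structure theorem of Buchsbaum and Eisenbud, and the bound on the dimension is sharp. The proof attaches to the singularity a holomorphic family of pure spinors, and shows that this family is a linear projection of one without zeros. We then specialize to canonical threefold singularities, where we find equations for the versal base space. It can have arbitrarily many irreducible components, and all of them are smoothing components.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is concerned with the smoothing problem for isolated Gorenstein singularities. Let $(X,0)$ be the germ of an isolated singularity of dimension $n\ge 1$. By a theorem of Grauert, it has a miniversal deformation over an analytic germ $\Def(X)$, whose Zariski tangent space is $T^1_X$. An irreducible component of $\Def(X)$ is a \textsl{smoothing component} if the general fiber over it is nonsingular, and $X$ is \textsl{smoothable} if such a component exists. One would like to know how large the simplest invariants of $X$, its multiplicity and its embedding codimension, have to be before smoothability can fail.

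The classical positive results come from structure theorems for the equations. Complete intersections are smoothable. Cohen--Macaulay singularities of codimension $2$ are determinantal, and are smoothable for $n\le 3$; see \cite{Schaps}. Gorenstein singularities of codimension $3$ are Pfaffian by \cite{BE}, and are smoothable for $n\le 6$; see \cite{Waldi}. In all of these cases $\Def(X)$ is smooth. We refer to \cite{Greuel} for a survey. A Gorenstein singularity of codimension at least $4$ has multiplicity at least $6$, so these results cover multiplicity at most $5$. In the other direction, the cone over an elliptic normal curve of degree at least $10$ is not smoothable, see \cite{Pinkham}, and neither is the anticanonical cone over $\mathbb{F}_1$, a threefold singularity of multiplicity $8$; see \cite{Altmann, Gross}.

The first remaining case is that of multiplicity $6$ and codimension $4$. Here there are two new difficulties:
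\begin{enumerate}[(1)]
\item Deformations can be obstructed, and no single matrix format accounts for all of them. For the cone over a del Pezzo surface of degree $6$, the space $\Def(X)$ is the union of a plane and a line; see \cite{Altmann}. These components come from $\PP^2\times\PP^2$ and $\PP^1\times\PP^1\times\PP^1$, the models for the formats Tom and Jerry of \cite{BKR}.
\item Smoothability fails already for $n=4$, since the cone over the Segre embedding of $\PP^1\times\PP^1\times\PP^1$ is rigid.
\end{enumerate}
Several special singularities of this kind are well understood. Up to a smooth factor, the base space for six general lines in $\C^5$ is the cone over the Grassmannian $G(2,5)$; see \cite{LP, Stevens25}. For simple elliptic singularities of degree $6$ it is the cone over $\PP^1\times\PP^2$, and cusps of degree $6$ can be treated in the same way; see \cite{Stevens98}. In dimension $3$, Gross \cite[Theorem 5.8]{Gross} smoothed the singularities of multiplicity $6$ obtained by a primitive contraction of a divisor to a point on a smooth Calabi--Yau threefold. As far as we know, the general question has been open even for normal surfaces and for canonical threefolds. Our main result answers it.

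\begin{theorem}\label{main}
Every isolated Gorenstein singularity of multiplicity at most $6$ and dimension at most $3$ is smoothable.
\end{theorem}

There is no hypothesis on the geometric genus or on the tangent cone, and $X$ need not be weighted homogeneous.

The paper is organized as follows. A general projection presents $X$ as a cover of $(\C^n,0)$ of degree $6$. In Section~\ref{SecAlg}, we show that such a cover is described by a holomorphic map
$$c\colon (\C^n,0)\lra (\Sigma,0),$$
where $\Sigma\subset\C^{16}$ is the cone of even pure spinors in $\bigwedge\C^5$. The singularities of codimension $4$ lie exactly over the zeros of $c$. The appearance of $\Sigma$ is not new. Casnati and Notari \cite{CN} showed that the Gorenstein algebra with Hilbert function $(1,4,1)$ is obstructed, and Ranestad and Schreyer \cite[Section 5]{RS} found the spinor variety at the corresponding points of the variety of polar simplices (see also \cite{JRS}). We need a version over an arbitrary base ring, and we prove it by a direct calculation.

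It remains to move $c$ away from the vertex of $\Sigma$. A dimension count is not enough, because a map to a singular space need not deform off the singular locus. Section~\ref{SecSpin} deals with this point by means of the following structure theorem.

\begin{theorem}[= Theorem~\ref{lifting}]\label{introlifting}
Let $n\le 3$, and let $c\colon(\C^n,0)\to\Sigma$ be a holomorphic germ with an isolated zero. Then, for some $m$, there is a holomorphic family $s$ of nonzero pure spinors in $\bigwedge\C^{5+m}$ whose projection to $\bigwedge\C^5$ is $c$.
\end{theorem}

The nonzero pure spinors of a given parity form a homogeneous space, so $s$ can be moved freely. In Section~\ref{SecSmooth}, we use this to prove Theorem~\ref{main}.

In Section~\ref{SecCan}, we turn to canonical threefold singularities and describe all of their deformations. For $\nu\ge1$, let $B_\nu\subset\C^{4\nu}$ be the scheme of quadruples $(P,a,b_1,b_2)$ of polynomials in a variable $z$, with $P$ monic of degree $\nu$ and $a,b_1,b_2$ of degree less than $\nu$, such that
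$$ab_1\equiv ab_2\equiv 0 \pmod P.$$
We regard $B_\nu$ as a germ at the point $(z^\nu,0,0,0)$.

\begin{theorem}\label{canonical}
Let $(X,0)$ be an isolated Gorenstein canonical singularity of dimension $3$, multiplicity $6$ and embedding codimension $4$. Then there is an integer $\nu\ge1$ such that the following hold:
\begin{enumerate}
\item $\Def(X)\times(\C^l,0)\cong B_\nu\times(\C^k,0)$ for some $k$ and $l$.
\item $\Def(X)$ has exactly $\nu+1$ irreducible components. Their dimensions are consecutive integers, and their normalizations are smooth.
\item Every irreducible component is a smoothing component.
\end{enumerate}
\end{theorem}

The case $\nu=1$ includes the cone over the sextic del Pezzo surface. In Section~\ref{SecEx}, we show that every $\nu$ occurs, and we discuss the bounds in Theorem~\ref{main}. For threefolds, only multiplicity $7$ lies between Theorem~\ref{main} and the cone over $\mathbb{F}_1$. We do not decide that case.

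\subsection*{Notation and conventions}
All rings are commutative $\C$-algebras, and all singularities are complex analytic germs of positive dimension. The \textsl{codimension} of a singularity is its embedding dimension minus its dimension. A \textsl{Lagrangian} in a nondegenerate quadratic space of dimension $2N$ is an isotropic subspace of dimension $N$. We fix $E=\C^5$, with basis $e_1,\dots,e_5$, and write $e_{ij}=e_i\wedge e_j$, and so on.

\section{Gorenstein algebras of rank six}\label{SecAlg}

Write an element of $\bigwedge^{\ev}E$ as $q+M+Y$, with terms of degrees $0$, $2$ and $4$. We identify $M=\sum_{i<j}m_{ij}e_{ij}$ with a skew-symmetric matrix, and $Y$ with the column vector $y$ defined by $e_i\wedge Y=-y_ie_{12345}$. The ideal of the cone $\Sigma$ of even pure spinors is generated by the ten quadrics
\begin{equation}\label{spinoreq}
qY=\tfrac12 M\wedge M,\qquad My=0;
\end{equation}
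see \textit{e.g.} \cite{Mukai}.

\begin{definition}
Let $A$ be an algebra over a ring $R$. A \textsl{frame} for $A$ consists of an $R$-linear map $\varphi\colon A\to R$ and an $R$-basis $1,t,u,v,w,\sigma$ of $A$ with the following properties:
\begin{enumerate}
\item For the form $\langle x,x'\rangle=\varphi(xx')$, we have $\langle 1,\sigma\rangle=\langle t,w\rangle=\langle u,v\rangle=1$, and all other pairings of basis elements are $0$.
\item If $V$ is the span of $t,u,v,w$, then $\varphi(uvx)=0$ for every $x\in V$.
\end{enumerate}
\end{definition}

In particular $\varphi(1)=0$. Functionals normalized in this way also appear in \cite{HJNY}. A frame determines the symmetric trilinear form $C(x_1,x_2,x_3)=\varphi(x_1x_2x_3)$ on $V$. By (ii), four of its twenty coefficients vanish. Eight of the others are
\begin{gather*}
q=C_{ttt},\quad r=C_{ttu},\quad a=C_{ttv},\quad d=C_{ttw},\\
b=C_{tuu},\quad f=C_{tuw},\quad g=C_{tvv},\quad e=C_{uuu}.
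\end{gather*}
The remaining eight, $q',r',\dots,e'$, are obtained from these by the symmetry $t\leftrightarrow w$, $u\leftrightarrow v$. The \textsl{spinor} of the framed algebra is the element $c=q+M+Y$ of $\bigwedge^{\ev}E\otimes R$ given by
$$M=\begin{pmatrix}
0&r&a&b&g\\
-r&0&-d&e&-2f'\\
-a&d&0&2f&-e'\\
-b&-e&-2f&0&d'\\
-g&2f'&e'&-d'&0
\end{pmatrix},\qquad
y=\begin{pmatrix}q'\\ r'\\ -a'\\ b'\\ -g'\end{pmatrix}.$$
In these coordinates, the equations \eqref{spinoreq} are
\begin{equation}\label{ten}
\begin{aligned}
qg'&=2rf-ae-bd, &\qquad gq'&=2f'r'-e'a'-d'b',\\
qb'&=2af'-re'-dg, & bq'&=2fa'-er'-d'g',\\
qa'&=rd'+2bf'+eg, & aq'&=dr'+2fb'+e'g',\\
qr'&=ad'+be'+2fg, & rq'&=da'+eb'+2f'g',\\
qq'&=dd'-ee'+4ff', & rr'+bb'&=aa'+gg'.
\end{aligned}
\end{equation}

\begin{proposition}\label{algebras}
For every ring $R$, taking the spinor gives a bijection from the set of isomorphism classes of framed $R$-algebras to $\Sigma(R)$. It is compatible with base change.
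\end{proposition}

\begin{proof}
Given $C$, define a product $*$ on $V$ by $\langle x_1*x_2,x_3\rangle=C(x_1,x_2,x_3)$. In a framed algebra, multiplication by $x\in V$ is an operator $L_x$ of the form
\begin{equation}\label{Lx}
L_x1=x,\qquad L_xx'=x*x'+\langle x,x'\rangle\sigma+h(x,x'),\qquad L_x\sigma=h^\sharp(x)+\ell(x).
\end{equation}
Here $h$ is a symmetric bilinear form on $V$, $h^\sharp$ is the corresponding endomorphism of $V$, and $\ell$ is a linear form on $V$. Conversely, for any $C$, $h$ and $\ell$, these formulas define self-adjoint operators on $A=R\oplus V\oplus R\sigma$. If the operators commute, they generate a commutative algebra acting on $A$ with cyclic vector $1$, and this makes $A$ a framed algebra. So we must show that there exist $h$ and $\ell$ for which the $L_x$ commute if and only if \eqref{ten} holds, and that $h$ and $\ell$ are then unique.

The commutator $[L_x,L_{x'}]$ is skew-adjoint and kills $1$. The associated skew forms vanish on $V\times V$ if and only if
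\begin{equation}\label{quartic}
\langle x_1*x_2,x_3*x_4\rangle+\langle x_1,x_2\rangle h(x_3,x_4)+h(x_1,x_2)\langle x_3,x_4\rangle
\end{equation}
is symmetric in $x_1,\dots,x_4$. Up to the symmetry $t\leftrightarrow w$, $u\leftrightarrow v$, the products are
\begin{align*}
t*t&=qw+rv+au+dt, & t*u&=rw+bv+ft, & t*v&=aw+gu+f't,\\
t*w&=dw+fv+f'u+d't, & u*u&=bw+ev+g't, & u*v&=0.
\end{align*}
We compare the values of \eqref{quartic} on the different ways of splitting a quartic monomial into two pairs. This gives twenty conditions. Eight of them are
\begin{align*}
t^2u^2&:\ qg'+bd+ae=2rf, & t^2v^2&:\ qb'+dg+re'=2af',\\
t^2uv&:\ h_{tt}=rf'+af+bg, & tu^2w&:\ h_{uu}=ra'+f^2-bd'-dg'-ef',\\
t^2uw&:\ h_{tu}=qa'+ag'-rd'-bf', & tu^2v&:\ h_{tu}=ag'+bf'+eg,\\
t^2vw&:\ h_{tv}=qr'+rb'-ad'-fg, & tuv^2&:\ h_{tv}=rb'+fg+be',
\end{align*}
and eight more follow by the symmetry. The last four are
\begin{align*}
t^2w^2&:\ 2h_{tw}=qq'+rr'+aa'-dd'-2ff',\\
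u^2v^2&:\ 2h_{uv}=bb'+gg'+ee',\\
tuvw&:\ rr'+ff'+bb'=aa'+ff'+gg'=h_{tw}+h_{uv}.
\end{align*}
These conditions determine the ten coefficients of $h$, and eliminating $h$ leaves exactly \eqref{ten}.

Now suppose that they hold. Then $[L_x,L_{x'}]=N_{T(x,x')}$ for an alternating map $T\colon V\times V\to V$, where
$$N_T(\xi)=\langle T,\xi\rangle 1-\langle 1,\xi\rangle T.$$
Evaluating on $\sigma$ shows that
\begin{equation}\label{Tell}
T(x,x')=T_0(x,x')+\ell(x)x'-\ell(x')x,
\end{equation}
with $T_0$ independent of $\ell$. For $\xi\in V$, we have $\langle[L_x,N_T]\xi,\xi\rangle=2\langle x,\xi\rangle\langle T,\xi\rangle$. Let $x_1,\dots,x_4$ be a basis of $V$, and put $T_{jk}=T(x_j,x_k)$. The Jacobi identity then gives
$$x_i\cdot T_{jk}+x_j\cdot T_{ki}+x_k\cdot T_{ij}=0\quad\text{in }\Sym^2V.$$
Take $i,j,k$ distinct. Reducing modulo $x_j$ and $x_k$, we see that $T_{jk}=\lambda_{jk}x_k-\lambda_{kj}x_j$ for some $\lambda_{jk},\lambda_{kj}\in R$. The coefficient of $x_ix_k$ gives $\lambda_{jk}=\lambda_{ji}$. Hence $T(x,x')=\lambda(x)x'-\lambda(x')x$ for a linear form $\lambda$. By \eqref{Tell}, there is exactly one $\ell$ for which $T=0$.
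\end{proof}

We write $A_c$ for the framed algebra with spinor $c$. We shall use the following change of basis. For a linear form $\lambda$ on $V$, with dual vector $\lambda^\sharp$, the substitution
\begin{equation}\label{translate}
x\longmapsto x-\lambda(x)\quad(x\in V),\qquad \sigma\longmapsto\sigma+\lambda^\sharp-\tfrac12\lambda(\lambda^\sharp)
\end{equation}
preserves condition (i). It subtracts
$$\lambda(x_1)\langle x_2,x_3\rangle+\lambda(x_2)\langle x_1,x_3\rangle+\lambda(x_3)\langle x_1,x_2\rangle$$
from $C$. In particular it subtracts $\lambda(t)$, $2\lambda(u)$, $2\lambda(v)$, $\lambda(w)$ from $C_{uvt}$, $C_{uvu}$, $C_{uvv}$, $C_{uvw}$. Thus a basis satisfying (i) can be made to satisfy (ii) by a unique choice of $\lambda$.

\begin{lemma}\label{vertex}
Let $c\in\Sigma(\C)$. Then $\Spec A_c$ has a point of embedding dimension at least $4$ if and only if $c=0$.
\end{lemma}

\begin{proof}
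If $c=0$, then $h=\ell=0$, and $A_c$ is local with Hilbert function $(1,4,1)$. Conversely, an Artinian Gorenstein local ring of embedding dimension at least $4$ has length at least $6$. So if there is such a point, then $A_c$ is local and the cube of its maximal ideal is $0$. Let $\lambda$ be the restriction to $V$ of the residue map. The substitution \eqref{translate} then makes $C$ vanish. By the uniqueness just noted, $\lambda=0$, and so $c=0$.
\end{proof}

\begin{lemma}\label{frames}
Let $R$ be an analytic local ring, and let $A$ be a local $R$-algebra which is free of rank $6$ and has Gorenstein closed fiber. Then $A$ has a frame. Moreover, for every proper ideal $J\subset R$, every frame of $A/JA$ lifts to $A$.
\end{lemma}

\begin{proof}
We begin with the second statement. Lift $\varphi$ so that $\varphi(1)=0$. Lift $\sigma$, rescale it, and subtract a multiple of $1$, so that $\langle1,\sigma\rangle=1$ and $\langle\sigma,\sigma\rangle=0$. Then lift $t,u,v,w$ to the orthogonal complement of $1$ and $\sigma$. Their Gram matrix is the required one times $1+N$, where $N\equiv0 \bmod J$, and we correct them by $(1+N)^{-1/2}$. Finally apply \eqref{translate}. None of these corrections changes anything modulo $J$.

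It now suffices to find a frame when $R=\C$. Choose $\varphi$ to be nonzero on the socle, with $\varphi(1)=0$. The form $\langle\ ,\ \rangle$ is then nondegenerate and $1$ is isotropic, so there is a basis satisfying (i). We apply \eqref{translate} once more.
\end{proof}

\begin{corollary}\label{spinorofX}
Let $(X,0)$ be an isolated Gorenstein singularity of dimension $n\le3$, multiplicity at most $6$ and codimension at least $4$. Put $R=\C\{z_1,\dots,z_n\}$. Then $\OO_{X,0}\cong A_c$ for some $c\in\Sigma(R)$ with an isolated zero at the origin.
\end{corollary}

\begin{proof}
Choose $z_1,\dots,z_n$ generating a reduction of the maximal ideal. Since $\OO_{X,0}$ is Cohen--Macaulay, it is a free $R$-module whose rank is the multiplicity. The closed fiber is Gorenstein of embedding dimension at least $4$, so the rank is $6$. By Lemma~\ref{frames}, $\OO_{X,0}\cong A_c$, and $c(0)=0$ by Lemma~\ref{vertex}. The same lemma shows that over each zero of $c$ there is a point of $X$ of embedding dimension at least $4>n$. Such a point is singular, so the zero of $c$ is isolated.
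\end{proof}

\section{Pure spinors over a regular local ring}\label{SecSpin}

We first recall some facts from \cite{Chevalley}. For a vector space $W$, give $W\oplus W^*$ the quadratic form $Q(w+\xi)=\xi(w)$. This space acts on $\bigwedge W$ by exterior multiplication and contraction. A nonzero element $s\in\bigwedge W$ is a \textsl{pure spinor} if its annihilator $L(s)\subset W\oplus W^*$ is a Lagrangian. Every Lagrangian is the annihilator of a pure spinor, unique up to a scalar, and this embeds the variety of Lagrangians in $\PP(\bigwedge W)$. That variety has two components, which correspond to even and odd spinors. Each is homogeneous under the spin group.

We take $W=E\oplus I$, where $I$ is a vector space of dimension $m$, and we write
$$H=E\oplus E^*,\qquad H_I=H\oplus I\oplus I^*.$$
Let $\pr\colon\bigwedge(E\oplus I)\to\bigwedge E$ be the algebra homomorphism which is the identity on $E$ and kills $I$. For a Lagrangian $L\subset H_I$, we have $L\cap I=0$ if and only if the projection $L\to I^*$ is surjective. In that case the kernel of this projection maps isomorphically onto a Lagrangian in $H$, called the \textsl{reduction} of $L$.

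\begin{lemma}\label{projection}
Let $s\in\bigwedge(E\oplus I)$ be a pure spinor, and let $L=L(s)$.
\begin{enumerate}
\item We have $\pr(s)\neq0$ if and only if $L\cap I=0$. In this case $\pr(s)$ is pure, and its annihilator is the reduction of $L$.
\item The Lagrangians which meet $I$ nontrivially form a closed subset of codimension at least $5$ in the variety of Lagrangians.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $i_1,\dots,i_m$ be a basis of $I$. Then $\pr(s)\ne0$ if and only if $i_1\cdots i_m\,s\neq0$. This product vanishes if a nonzero element of $I$ kills $s$. If $L\cap I=0$, choose $l_1,\dots,l_m\in L$ mapping to the dual basis of $I^*$. The Clifford relations give $l_m\cdots l_1\,i_1\cdots i_m\,s=s$, so the product is nonzero. The last assertion follows from the identity $\pr((x+i)s)=x\pr(s)$ for $x\in H$ and $i\in I$.

(ii) The Lagrangians containing a given isotropic line have codimension $m+4$, and $\PP(I)$ has dimension $m-1$.
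\end{proof}

The main result of this section is the following.

\begin{theorem}\label{lifting}
Let $R=\C\{z_1,\dots,z_n\}$ with $1\le n\le3$, and let $c\in\Sigma(R)$ have an isolated zero at the origin. Then there exist a vector space $I$ and a holomorphic germ $s\colon(\C^n,0)\to\bigwedge^{\ev}(E\oplus I)$, whose values are nonzero pure spinors, such that $\pr(s)=c$.
\end{theorem}

Let $\m$ be the maximal ideal of $R$, and let $U=\Spec R-\{\m\}$. The spinor $c$ defines a Lagrangian subbundle $S\subset H\otimes\OO_U$. Our aim is to write $S$ as the reduction of a Lagrangian subbundle defined on all of $\Spec R$. The method is related to algebraic surgery in the theory of Witt groups (\textit{cf.} \cite{BW}), and to the use of Lagrangian subbundles in codimension $3$ by Eisenbud, Popescu and Walter \cite{EPW}.

\begin{definition}
Let $H'$ be a nondegenerate quadratic space, and let $S'\subset H'\otimes\OO_U$ be a Lagrangian subbundle. A \textsl{free model} of $S'$ consists of a vector space $I$, a free $R$-module $F$ and a homomorphism
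$$\alpha\colon F\lra(H'\oplus I\oplus I^*)\otimes R$$
whose restriction to $U$ is the inclusion of a Lagrangian subbundle which surjects onto $I^*\otimes\OO_U$ and has reduction $S'$. The \textsl{defect} of the model is the length of $\Coker\alpha^T$, where $\alpha^T$ is the transpose of $\alpha$.
\end{definition}

The defect is finite. It is zero exactly when $\alpha$ is the inclusion of a direct summand.

\begin{lemma}\label{enlarge}
Let $N\subseteq\Gamma(U,S'^*)$ be a finitely generated $R$-submodule containing the image $N_0$ of $H'\otimes R$. Suppose that $N$ has projective dimension at most $1$, and that $\Sym^2N$ has no nonzero submodule of finite length. Then $S'$ has a free model whose defect is at most the length of $N/N_0$.
\end{lemma}

\begin{proof}
Since $H'\otimes\OO_U\to S'^*$ is surjective, $N|_U=S'^*$. Choose a free resolution
$$0\lra I\otimes R\xrightarrow{\ \delta^T\ }F^*\lra N\lra0.$$
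Over $U$, the map $\delta\colon F\to I^*\otimes R$ is surjective with kernel $S'$. Lift the map $H'\otimes R\to N$ to $F^*$, and let $\beta\colon F\to H'\otimes R$ be the transpose of this lift. Then $\beta$ restricts to the given inclusion on $S'$.

The quadratic form $Q\circ\beta\in\Sym^2F^*$ vanishes on $S'$. Its image in $\Sym^2N$ is therefore supported at $\m$, and so it is zero by hypothesis. The kernel of $\Sym^2F^*\to\Sym^2N$ is the image of $I\otimes F^*$. Hence there is a homomorphism $\gamma\colon F\to I\otimes R$ such that
$$Q(\beta x)=\langle\gamma x,\delta x\rangle\qquad\text{for all }x\in F.$$
It follows that $\alpha=(\beta,-\gamma,\delta)$ has isotropic image. At each point of $U$ it is injective, because $\beta$ is injective on the kernel of $\delta$. As $\operatorname{rank}F=\operatorname{rank}S'+\dim I$, the map $\alpha$ is a free model of $S'$. Finally, the image of $\alpha^T$ contains the images of $\beta^T$ and $\delta^T$, so $\Coker\alpha^T$ is a quotient of $N/N_0$.
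\end{proof}

\begin{proof}[Proof of Theorem~\ref{lifting}]
If $n=1$, write $c=z_1^kc_0$ with $c_0(0)\neq0$. Let $I$ have basis $i_1,i_2$. Every nonzero element of $\bigwedge^{\ev}I$ is pure, so we can take $s=c_0\wedge(z_1^k+i_1\wedge i_2)$.

Now let $n\ge2$. It suffices to find a free model of $S$ of defect zero. Indeed, such a model is a Lagrangian subbundle of $H_I\otimes R$, and so it is the annihilator of a family $s$ of pure spinors with $s(0)\ne0$. By Lemma~\ref{projection}, the spinors $\pr(s)$ and $c$ have no zeros on $U$ and have the same annihilator there. In particular $s$ is even. They differ by a unit of $\Gamma(U,\OO_U)=R$, which we absorb into $s$.

\subsubsection*{The case $n=2$}
The module $\Gamma(U,S)$ is reflexive, hence free. It gives a free model of $S$ with $I=0$. We show that a free model $\alpha\colon F\to H_I\otimes R$ of positive defect can be replaced by one of smaller defect.

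Choose a submodule $N\subset F^*$ of colength $1$ which contains the image of $\alpha^T$. Then $N\cong\m\oplus R^k$ for some $k$, so $N$ has projective dimension $1$. Since $\m$ is generated by a regular sequence, $\Sym^2\m\cong\m^2$. Thus
$$\Sym^2N\cong\m^2\oplus\m^{\oplus k}\oplus\Sym^2R^k$$
is torsion free. Apply Lemma~\ref{enlarge} with $H'=H_I$ and $S'=\alpha(F)|_U$. We obtain a free model of $S'$ whose defect is smaller than that of $\alpha$. Reduction can be carried out in two stages, so this is also a free model of $S$. By induction, there is a free model of defect zero.

\subsubsection*{The case $n=3$}
Take $N=\Gamma(U,S^*)$. This module is reflexive, so it has depth at least $2$ and a free resolution $0\to G_1\to G_0\to N\to0$. The associated complex
$$0\lra\textstyle\bigwedge^2G_1\lra G_1\otimes G_0\lra\Sym^2G_0$$
has cokernel $\Sym^2N$. It is exact on $U$, where $N$ is locally free. By the acyclicity lemma \cite[Lemme 1.8]{PS}, a complex of finite free $R$-modules of length at most $3$ whose higher homology has finite length has no higher homology. Thus $\Sym^2N$ has projective dimension at most $2$, and hence positive depth. Lemma~\ref{enlarge} now gives a free model $\alpha$ of $S$.

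Its defect is automatically zero. To see this, consider the complex
$$0\lra F\xrightarrow{\ \alpha\ }H_I\otimes R\xrightarrow{\ \alpha^T\ }F^*.$$
It is exact on $U$, because $F|_U$ is a Lagrangian subbundle. By the acyclicity lemma again, $\Coker\alpha^T$ has projective dimension at most $2$. A nonzero $R$-module of finite length has projective dimension $3$. Therefore $\Coker\alpha^T=0$.
\end{proof}

\begin{remark}
After exchanging some basis vectors of $E\oplus I$ with their duals, $L(s)$ is the graph of a skew-symmetric matrix over $R$. Up to signs and a common unit, the sixteen coordinates of $c$ are then Pfaffians of principal submatrices of this one matrix. In this sense Theorem~\ref{lifting} plays the role of the theorem of Buchsbaum and Eisenbud, with the Pfaffians appearing in the multiplication table of $\OO_{X,0}$.
\end{remark}

\section{The general case: Existence of smoothings}\label{SecSmooth}

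Let $(X,0)$ be an isolated Gorenstein singularity of dimension $n\le3$. Choose a small representative $\mathcal{X}\to D$ of its miniversal deformation. We may assume that the fibers are Gorenstein, that the critical locus is finite over $D$, and that the irreducible components of $D$ correspond to those of $\Def(X)$.

We use two standard results. First, an isolated Gorenstein singularity of codimension at most $3$ is unobstructed, and it is smoothable if its dimension is at most $6$; see \cite{BE, Waldi}. Indeed, it is either a complete intersection or a pullback of a generic Pfaffian variety, whose singular locus has codimension at least $7$. Second, by openness of versality (\textit{cf.} \cite{Flenner, Greuel}), we may assume that the germ of $D$ at each point $p$ is smooth over the product of the miniversal base spaces of the singular points of the fiber $X_p$. Together these give the following.

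\begin{lemma}\label{opennesslemma}
Suppose that all singular points of $X_p$ have codimension at most $3$. Then $D$ is smooth at $p$, and the component of $D$ containing $p$ is a smoothing component. \qed
\end{lemma}

A holomorphic family of maps $c_\tau\colon\Delta\to\Sigma$, where $\Delta$ is a ball in $\C^n$, defines by Proposition~\ref{algebras} a flat family of covers $X_\tau\to\Delta$ of degree $6$. Suppose that $c_\tau$ has no zeros. By Lemma~\ref{vertex}, the fibers of $X_\tau\to\Delta$ then have embedding dimension at most $3$ at every point. So $X_\tau$ has embedding dimension at most $n+3$ at every point, \textit{i.e.} all of its singularities have codimension at most $3$.

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $X$ has codimension at least $4$. By Corollary~\ref{spinorofX}, it is defined by a spinor $c$ with an isolated zero. Write $c=\pr(s)$ as in Theorem~\ref{lifting}, and choose a ball $\Delta$ on which $s$ is defined and has no zeros. For $g$ in the group $G=\operatorname{Spin}(H_I)$, set
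$$c_g(z)=\pr(g\cdot s(z)).$$
By Lemma~\ref{projection}(i), $c_g$ takes values in $\Sigma$. Thus the covers $X_g$ form a deformation of $X$ over the germ $(G,1)$.

The group $G$ is transitive on each component of the variety of Lagrangians. By Lemma~\ref{projection}, for each fixed $z$ the equation $c_g(z)=0$ therefore defines a subset of $G$ of codimension at least $5$. Hence
$$\dim\{(z,g)\in\Delta\times G: c_g(z)=0\}\le n+\dim G-5<\dim G.$$
The projection of this analytic set to $G$ has measure zero. So there are elements $g$ arbitrarily close to $1$ for which $c_g$ has no zeros. Let $p\in D$ be the image of such a $g$ under a classifying map. If $g$ is close enough to $1$, then $X_p$ is isomorphic near each of its singular points to an open subset of $X_g$. These points have codimension at most $3$, and Lemma~\ref{opennesslemma} shows that $X$ is smoothable.
\end{proof}

\section{The canonical case: Components of the base space}\label{SecCan}

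In this section, $X$ is as in Theorem~\ref{canonical}, $R=\C\{z_1,z_2,z_3\}$, and $c\in\Sigma(R)$ is a spinor defining $X$. We also write $z$ for $z_3$. The assumption that $X$ is canonical enters only through the next lemma.

\begin{lemma}\label{ranktwo}
The differential of $c$ at the origin has rank at least $2$.
\end{lemma}

\begin{proof}
Suppose not. After a linear change of coordinates, the coordinates of $c$ lie in the ideal $(z_1)+\m^2$. Under the substitution $z_1=y_1z^2$, $z_2=y_2z$, we then have $c=z^2c'$ for a holomorphic map $c'$ to $\Sigma$. Let $X'$ be the cover defined by $c'$. Where $z\ne0$, the functional $\varphi'=z^4\varphi$ and the basis
$$1,\quad z^{-2}t,\quad z^{-2}u,\quad z^{-2}v,\quad z^{-2}w,\quad z^{-4}\sigma$$
form a frame of $A_c$ with spinor $c'$. This gives a morphism $X'\to X$ which is a local isomorphism where $z\ne0$.

The dualizing module $\omega_X=\Hom_R(A_c,\omega_R)$ is generated by $\varphi\otimes dz_1\wedge dz_2\wedge dz$. On $X'$ this generator becomes
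$$z^{-1}\,\varphi'\otimes dy_1\wedge dy_2\wedge dz,$$
which is not a section of $\omega_{X'}$. But $X$ is canonical, so the generator is holomorphic on a resolution of $X'$, and therefore it does lie in $\omega_{X'}$. This is a contradiction.
\end{proof}

Let $G_\Sigma$ be the identity component of the group of linear automorphisms of $\Sigma$. It contains the images of $\operatorname{Spin}(H)$ and of $GL(E)$, and it is transitive on $\Sigma-\{0\}$. For an Artinian local $\C$-algebra $\Lambda$ with residue field $\C$, put $R_\Lambda=R\otimes\Lambda$. The group
$$\Gamma(\Lambda)=G_\Sigma(R_\Lambda)\rtimes\operatorname{Aut}_\Lambda(R_\Lambda)$$
acts on $\Sigma(R_\Lambda)$. This action may change the isomorphism class of the associated algebra. It does not affect whether a spinor lifts to a larger Artinian ring, because the elements of $\Gamma$ always lift.

To a point $\beta=(P,a,b_1,b_2)$ of $B_\nu$ we attach the spinor
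$$c_\beta=z_1+z_2e_{12}+Pe_{13}+b_1e_{14}+b_2e_{15}+ae_{23}+\frac{ab_1}{P}\,e_{24}+\frac{ab_2}{P}\,e_{25}.$$
Here $Y=0$ and $M\wedge M=0$, so $c_\beta$ satisfies \eqref{spinoreq}. Let $\beta_0=(z^\nu,0,0,0)$, and let $B_\nu(\Lambda)$ denote the set of $\Lambda$-points which reduce to $\beta_0$.

\begin{proposition}\label{normalform}\leavevmode
\begin{enumerate}
\item We have $c=\gamma_0c_{\beta_0}$ for some $\nu\ge1$ and some $\gamma_0\in\Gamma(\C)$.
\item Let $J$ be a proper ideal of $\Lambda$, and let $c'\in\Sigma(R_\Lambda)$ reduce modulo $J$ to $c_\beta$, where $\beta\in B_\nu(\Lambda/J)$. Then $c'=\gamma c_{\beta'}$, where $\gamma\in\Gamma(\Lambda)$ and $\beta'\in B_\nu(\Lambda)$ reduce modulo $J$ to $1$ and $\beta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove both statements by the same sequence of reductions. In case (ii), each transformation can be taken to be the identity modulo $J$, since the terms that it removes vanish modulo $J$.

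First we arrange that the coefficients of $1$ and $e_{12}$ are $z_1$ and $z_2$. In case (ii), this is a change of coordinates. In case (i), the image of the differential of $c$ is a linear subspace of $\Sigma$, of dimension at least $2$ by Lemma~\ref{ranktwo}. Using $G_\Sigma$, we may assume that it contains $1$. It then contains a nonzero element of the form $M+Y$. Applying \eqref{spinoreq} to $1+\varepsilon(M+Y)$ for all $\varepsilon$ gives $Y=0$ and $M\wedge M=0$. Using $GL(E)$, we may assume that $M=e_{12}$. The coefficients of $1$ and $e_{12}$ in $c$ now have independent differentials, and we take them as the first two coordinates.

Let $E'$ be the span of $e_3,e_4,e_5$. Grouping terms by their degree in $E'$, we write the spinor as
$$(z_1+z_2e_{12})+(e_1\wedge\alpha_1+e_2\wedge\alpha_2)+(\mu_0+e_{12}\wedge\mu_1)+\omega\wedge e_{345},$$
where the $\alpha_i$ take values in $E'$, the $\mu_i$ in $\bigwedge^2E'$, and $\omega$ in the span of $e_1,e_2$. For $\eta\in E'$ and $i=1,2$, consider multiplication by $e_i\wedge\eta$, and contraction with $e_i^*$ followed by multiplication by $\eta$. These operators lie in the Lie algebra of $G_\Sigma$ and raise the degree in $E'$ by $1$. Allow $\eta$ to have coefficients in $R_\Lambda$. The exponentials of these operators then fix the first term, and they change $\alpha_1,\alpha_2$ by arbitrary multiples of $z_1$ and $z_2$. Thus we may assume that $\alpha_1$ and $\alpha_2$ depend only on $z$.

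One component of the equation $qY=\frac12M\wedge M$ is
$$z_1\mu_1=z_2\mu_0-\alpha_1\wedge\alpha_2.$$
Setting $z_1=z_2=0$ gives $\alpha_1\wedge\alpha_2=0$. Hence $\mu_0=z_1\mu$ and $\mu_1=z_2\mu$ for some $\mu$. Multiplication by $\exp(-\mu)$ removes $\mu_0$ and $\mu_1$ without changing the $\alpha_i$. Now $M\wedge M=0$, so $z_1Y=0$ and $\omega=0$.

We are left with the $2\times3$ matrix $(\alpha_{ij})$ whose rows are $\alpha_1,\alpha_2$. Its $2\times2$ minors vanish. The subgroup $SL_2\times GL_3$ of $GL(E)$ fixes $1$ and $e_{12}$, and acts on this matrix by row and column operations. In case (i), the matrix is nonzero and vanishes at $z=0$, because $c$ has an isolated zero. Its Smith normal form has the single nonzero entry $\alpha_{11}=z^\nu$, with $\nu\ge1$.

In case (ii), by Weierstrass preparation we can rescale the first column so that $\alpha_{11}$ is a monic polynomial $P'$ of degree $\nu$. By Weierstrass division, row and column operations then replace $\alpha_{21},\alpha_{12},\alpha_{13}$ by polynomials $a',b_1',b_2'$ of degree less than $\nu$. Uniqueness in these two theorems shows that the operations are trivial modulo $J$. Finally, the vanishing of the minors gives $P'\alpha_{2,j+1}=a'b_j'$ for $j=1,2$. Thus $\beta'=(P',a',b_1',b_2')$ lies in $B_\nu(\Lambda)$, and the spinor is $c_{\beta'}$.
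\end{proof}

By (i), the integer $\nu$ is the colength of the ideal generated by the coordinates of $c$.

\begin{proof}[Proof of Theorem~\ref{canonical}]
(i) Let $\Gamma_1(\Lambda)$ be the kernel of $\Gamma(\Lambda)\to\Gamma(\C)$, and let $\mathbf{Def}_X$ be the deformation functor of $X$. Define
$$\Psi\colon B_\nu(\Lambda)\times\Gamma_1(\Lambda)\lra\mathbf{Def}_X(\Lambda)$$
by sending $(\beta,\gamma)$ to the algebra with spinor $\gamma_0\gamma c_\beta$. We claim that $\Psi$ is smooth.

Let $(\beta,\gamma)$ be defined over $\Lambda/J$, and let $A'$ be a deformation over $\Lambda$ which lifts $\Psi(\beta,\gamma)$. Lifting $z_1,z_2,z_3$ to $A'$ makes it a free $R_\Lambda$-module of rank $6$. By Lemma~\ref{frames} the frame lifts, so $A'$ is defined by a spinor $c'$ lifting $\gamma_0\gamma c_\beta$. Lift $\gamma$ to $\tilde\gamma\in\Gamma_1(\Lambda)$. Proposition~\ref{normalform}(ii), applied to $\tilde\gamma^{-1}\gamma_0^{-1}c'$, gives a lift of $(\beta,\gamma)$ which maps to $A'$. This proves the claim.

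The tangent space of $\Gamma_1$ is $(\operatorname{Lie}G_\Sigma\otimes R)\oplus\operatorname{Der}R$. Since $T^1_X$ is finite-dimensional, we can choose elements $\xi_1,\dots,\xi_k$ of the two summands whose images span the image of this tangent space in $T^1_X$. The spinors
$$\gamma_0\exp(\tau_1\xi_1)\cdots\exp(\tau_k\xi_k)\,c_\beta$$
define an analytic deformation of $X$ over $B_\nu\times(\C^k,0)$. By the claim, its Kodaira--Spencer map is surjective. Moreover, if the deformation given by a point $(\beta,\tau)$ over $\Lambda/J$ lifts to $\Lambda$, then $\beta$ lifts, and hence so does $(\beta,\tau)$. For a small extension, $T^1_X\otimes J$ acts transitively on the lifts of a deformation, so every such lift comes from a lift of $(\beta,\tau)$. Thus the family is formally versal, and its classifying map to $\Def(X)$ is smooth.

\smallskip
(ii) By (i), it is enough to prove the statement for $B_\nu$. For $0\le i\le\nu$, consider the affine space of tuples $(P_1,P_2,\tilde a,\tilde b_1,\tilde b_2)$, where $P_1$ and $P_2$ are monic of degrees $i$ and $\nu-i$, and where $\deg\tilde a<\nu-i$ and $\deg\tilde b_j<i$. It has dimension $2\nu+i$. Map it to $B_\nu$ by
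$$P=P_1P_2,\qquad a=P_1\tilde a,\qquad b_j=P_2\tilde b_j,$$
and let $B_{\nu,i}$ be the image. This map is finite, because multiplication of monic polynomials is finite, and $\beta_0$ has a single preimage.

The $B_{\nu,i}$ cover $B_\nu$, as one sees by taking $P_1=\gcd(P,a)$. At a general point of $B_{\nu,i}$, we have
\begin{equation}\label{gcd}
\gcd(P,a)=P_1,\qquad \gcd(P,b_1,b_2)=P_2,\qquad\gcd(P_1,P_2)=1.
\end{equation}
So the map is birational onto $B_{\nu,i}$ and is its normalization. If such a point lies on $B_{\nu,j}$, then $j\le i$ and $\nu-j\le\nu-i$, so $j=i$. Hence the $B_{\nu,i}$ are exactly the irreducible components of $B_\nu$.

\smallskip
(iii) By \eqref{gcd}, at a general point $\beta\in B_{\nu,i}$ the polynomials $P,a,b_1,b_2$ have no common root. Thus $\gamma_0c_\beta$ has no zeros, and the singularities of the corresponding fiber have codimension at most $3$. Now apply Lemma~\ref{opennesslemma}.
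\end{proof}

\section{Some examples}\label{SecEx}

\begin{example}
Every $\nu\ge1$ occurs in Theorem~\ref{canonical}. Let $X_1$ be the anticanonical cone over the smooth del Pezzo surface of degree $6$, and let $z_1,z_2,z$ be general linear forms. The construction in Lemma~\ref{frames} can be carried out homogeneously, with $t,u,v,w$ of degree $1$ and $\sigma$ of degree $2$. The spinor $c(z_1,z_2,z)$ is then linear and vanishes only at the origin, so its coordinates generate $\m$.

Let $X_\nu$ be defined by the spinor $c(z_1,z_2,z^\nu)$, whose coordinates generate an ideal of colength $\nu$. It is the cyclic cover of $X_1$ of degree $\nu$ branched along the cone over a smooth hyperplane section. Thus it is an isolated Gorenstein singularity. By \eqref{Lx}, the square of its maximal ideal is contained in $\m^2+\m V+R\sigma$. So $X_\nu$ has codimension $4$, and hence multiplicity $6$. Finally, it is weighted homogeneous, with $z_1,z_2,t,u,v,w$ of weight $\nu$ and $z$ of weight $1$. The generator $\varphi\otimes dz_1\wedge dz_2\wedge dz$ of its dualizing module has weight $-2\nu+(2\nu+1)=1>0$. By \cite{Watanabe}, $X_\nu$ is rational, and so it is canonical. Therefore $X_\nu$ has exactly $\nu+1$ smoothing components.
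\end{example}

\begin{example}
Theorem~\ref{main} fails in dimension $4$. Let $Z=\PP^1\times\PP^1\times\PP^1$ in its Segre embedding. The cone over $Z$ is an isolated Gorenstein singularity of multiplicity $6$. By the K\"unneth formula, $H^1(Z;\OO_Z(j))=H^1(Z;T_Z(j))=0$ for all $j$, so the cone is rigid by \cite{Schlessinger}. The general position argument of Section~\ref{SecSmooth} is still valid for $n=4$. It follows that Theorem~\ref{lifting} also fails for $n=4$.
\end{example}

\begin{example}
The anticanonical cone over $\mathbb{F}_1$ is a canonical Gorenstein threefold singularity of multiplicity $8$. Its base space is $\Spec\C[\varepsilon]/(\varepsilon^2)$, see \cite{Altmann}, so it is not smoothable. Together with Theorem~\ref{main}, this shows that the least multiplicity of a nonsmoothable isolated Gorenstein threefold singularity is $7$ or $8$. We do not know which of the two it is.
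\end{example}

\end{document}
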